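\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\Nm}{\mathsf{N}}
\newcommand{\Neg}{\mathsf{Neg}}
\newcommand{\Int}{\mathsf{Int}}
\newcommand{\Eq}{\mathsf{Eq}}
\newcommand{\Cub}{\mathsf{Cub}}
\newcommand{\Dom}{\mathsf{Dom}}
\newcommand{\card}[1]{\lvert #1 \rvert}
\newcommand{\pdiv}{\mathrel{|_p}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}

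\numberwithin{equation}{section}

\title[Hilbert's tenth problem for perfect closures]{Hilbert's tenth problem for perfect closures of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hilbert's tenth problem is undecidable over $\bF_p(t^{1/p^\infty})$,
and more generally over the perfect closure of every infinite finitely generated field of characteristic $p > 0$.
The new ingredient is a diophantine definition of $\bZ$ inside the value group $\bZ[1/p]$.
It comes from a family of plane cubic curves whose points have bounded degree of inseparability,
while their coordinates take every positive integer as a valuation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Hilbert's tenth problem over a field $K \supset \bF_p(t)$ asks for an algorithm that decides
whether a given polynomial with coefficients in $\bF_p[t]$ has a zero in $K$.
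Pheidas \cite{Phe91} and Videla \cite{Vid94} proved that there is no such algorithm for $K = \bF_q(t)$.
With suitable coefficient rings, this was extended to all global function fields
by Shlapentokh \cite{Shl96} and Eisentr\"ager \cite{Eis03},
and to larger constant fields by Kim--Roush \cite{KR92} and Eisentr\"ager--Shlapentokh \cite{ES17}, among others.

These proofs encode an integer $n$ by the functions of order $n$ at a fixed place.
They rest on two diophantine definitions, one for integrality at that place and one for the relation $y = x^{p^s}$.

Eisentr\"ager \cite{Eis05} took up the problem for the perfect closure
$L^{\perf} = \bigcup_n L^{1/p^n}$ of a global function field $L$,
and proved for $p > 2$ that its valuation rings are diophantine.
As far as we know, Hilbert's tenth problem for $L^{\perf}$ has remained open, even for $L = \bF_p(t)$.

\subsection{Main idea}

The value group of $K = L^{\perf}$ at a place $v$ is $\bZ[1/p]$.
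This breaks the usual argument, which recovers multiplication from congruences
and needs the fact that two small congruent integers are equal.
We therefore look for a diophantine subset of $K$ whose valuations are exactly the non-negative integers.

Let $\tau \in L$ be a uniformizer at $v$ and $G$ a general cubic form. We consider the curves
\[
xy = u \, G(x, y, 1), \qquad u = \frac{\tau^{m+1}}{G(\tau, \tau^m, 1)}, \qquad m = p^s,
\]
which form a diophantine family.
A $K$-point that is not defined over $L$ yields a nonzero logarithmic $1$-form on a curve.
Computing its degree, we find that all $K$-points are defined over $L^{1/p^e}$, with $e$ independent of $m$.
On the other hand, the reduction at $v$ is a polygon with $3(m+1)$ sides,
and the multiples of the point $(\tau, \tau^m)$ run through these sides one by one.
Hence $v(x)$ takes each of the values $1, 2, \dots, m$.

\subsection{Results}

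We prove (Corollary \ref{cor:finitely generated}) that Hilbert's tenth problem with coefficients in $\bF_p[t]$
is undecidable over the perfect closure of any finitely generated field containing $\bF_p(t)$.
There is no restriction on $p$.

More generally, let $L$ be finitely generated over a field $k$ of characteristic $p$,
and let $t \in L$ be transcendental over $k$. Assume that
\begin{equation} \label{eq:star} \tag{$*$}
\text{there are a prime $\ell \neq p$ and $n \geq 1$ such that $\bF_{p^{\ell^n}} \not\subset k$.}
\end{equation}
We show (Theorem \ref{thm:main}) that, for every recursively enumerable set $A \subset \bN$,
one polynomial defines the set $\{t^{p^s} \mid s \in A\}$ in all fields between $\bF_p(t)$ and $L^{\perf}$.
Hence the problem is undecidable over each of these fields.

When $L$ is a global function field, we also show (Theorem \ref{thm:value group}) that
the valuation ring of any place $v$ and the set $\{x \mid v(x) \in \bZ\}$ are diophantine in $L^{\perf}$.

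\subsection{Relations with earlier works}

The overall strategy is that of Pheidas \cite{Phe87}, \cite{Phe91}, and Proposition \ref{prop:Pheidas} is due to him.
Our definition of Frobenius orbits by shared values is close to that of Pasten \cite{Pas17}.
The use of norm equations and division algebras to define valuations is well established,
see Rumely \cite{Rum80}, \cite{KR92}, and \cite{Eis05}.
We prove the versions that we need, since they have to be valid over perfect fields.

Purely inseparable points were studied by Kim \cite{Kim97} for curves of higher genus,
by Ghioca \cite{Ghi10} for elliptic curves, and by R\"ossler \cite{Ros15} for abelian varieties.
Lemma \ref{lem:bounded level} is a uniform bound proved by a differential argument of the kind used by Kim and R\"ossler.
What is new is its combination with large component groups in Proposition \ref{prop:domain}.

\subsection{Structure of this paper}

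Section \ref{sec:preliminaries} fixes the setting and recalls how powers of $p$ define multiplication.

In Section \ref{sec:Frobenius} we give formulas for Frobenius orbits and for an approximate comparison of valuations.

In Section \ref{sec:cubics} we study the cubic curves above and obtain a diophantine set with integral valuations.

Section \ref{sec:undecidability} contains the proof of undecidability,
and Section \ref{sec:global} the exact definitions for global fields.

\section{Preliminaries} \label{sec:preliminaries}

Throughout, $p$ is a prime and $\bN = \{0, 1, 2, \dots\}$.

\subsection{Formulas} \label{subsec:formulas}

A \emph{formula} over a field $F$ is an expression built from polynomial equations with coefficients in $F$
by means of ``and'', ``or'', and existential quantifiers.
We say that it \emph{holds in} a field $M \supset F$ if it is true when the quantifiers range over $M$.
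A subset of $M^d$ defined by a formula is called \emph{diophantine}.

We allow the condition $x \neq 0$ and division by nonzero elements, since these are expressed by $\exists y \, (xy = 1)$.
A formula containing a fraction includes the condition that its denominator is nonzero.
Replacing ``or'' by products, we can rewrite any formula as the solvability of one finite system of equations,
simultaneously in all fields containing $F$.

\subsection{A pencil of cubic curves} \label{subsec:pencil}

\begin{lem} \label{lem:pencil}
There is a cubic form $G \in \overline{\bF}_p[X, Y, Z]$ such that
the curve $G = 0$ is smooth and meets $XYZ = 0$ transversally in nine points,
and every member of the pencil spanned by $XYZ$ and $G$ has at most ordinary double points.
\end{lem}
\begin{proof}
A cubic has a singularity worse than an ordinary double point at a given point if and only if
its constant term, its linear terms, and the discriminant of its quadratic part vanish there.
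Thus such cubics form a closed subset of $\bP^9$ of dimension at most $9 + 2 - 4 = 7$.
This subset does not contain $XYZ$, so a general line through $XYZ$ avoids it.
The other conditions also hold for general $G$.
\end{proof}

We fix such a form $G$. It does not vanish at the vertices of the triangle $XYZ = 0$.
Let $\cE \subset \bP^2 \times \bP^1$ be the surface $XYZ = uG$, where $u$ is the coordinate on $\bP^1$,
and let $\pi \colon \cE \to \bP^1$ be the projection.
Then $\cE$ is the blow-up of $\bP^2$ at the nine base points, and a fiber of $\pi$ is anticanonical.
Hence $\omega_{\cE/\bP^1} \cong \pi^* \cO(1)$.

Let $\Sigma \subset \bP^1$ be the finite set of geometric points with singular fiber, and let $D = \pi^{-1}(\Sigma)$.
At a singular point of a fiber, $\pi$ is \'etale locally of the form $(z_1, z_2) \mapsto z_1 z_2$.
So $D$ is a divisor with normal crossings, and we have an exact sequence
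\begin{equation} \label{eq:log sequence}
0 \to \pi^* \Omega^1_{\bP^1}(\log \Sigma) \to \Omega^1_{\cE}(\log D) \to \pi^* \cO(1) \to 0.
\end{equation}

\subsection{The standard setting} \label{subsec:setting}

Most of the paper takes place in the following situation.

\begin{setting} \label{setting}
Let $k$ be a perfect field of characteristic $p$,
and $C$ a smooth projective geometrically connected curve of genus $g$ over $k$.
Let $o \in C(k)$, and let $\tau \in k(C)$ be a uniformizer at $o$.
We are given a prime $\ell \neq p$, a subfield $\bF_q \subset k$ with $q = p^r$, and an element $a \in \bF_q$ such that
\begin{itemize}
\item $q \equiv 1 \pmod{\ell}$ and $q - \sqrt{q} > 4g + 6$,
\item $G$ and the nine base points are defined over $\bF_q$, and
\item $a$ is not an $\ell$-th power in $k$.
\end{itemize}
We put
\[
F = \bF_q(\tau) \ \subset \ L = k(C) \ \subset \ K = L^{\perf}.
\]
For each $P \in C(\bar{k})$, the order function of $L$ extends uniquely to a valuation
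$\ord_P \colon K^* \to \bZ[1/p]$. We write $v = \ord_o$.
\end{setting}

\begin{lem} \label{lem:setting}
Let $k$ be a perfect field satisfying \eqref{eq:star}, and $C$ a curve over $k$ as above.
Let $o \in C(\bar{k})$, and let $\tau \in \bar{k}(C)$ be a uniformizer at $o$.
After a finite extension of $k$, these data can be completed to those of Setting \ref{setting}.
\end{lem}
\begin{proof}
Let $\ell$ be as in \eqref{eq:star}.
The degrees $[k \bF_{p^{\ell^n}} : k]$ are unbounded,
so every finite extension of $k$ satisfies \eqref{eq:star} with the same $\ell$.
We may thus assume that $o$ and $\tau$ are defined over $k$,
and that $k$ contains a finite field $\bF_{q_0}$ with the first two properties.
The group of roots of unity of $\ell$-power order in $k$ is then nontrivial.
It is finite, because the field generated by all such roots of unity contains every $\bF_{p^{\ell^n}}$.
Let $a$ be a generator of this group, and take $\bF_q = \bF_{q_0}(a)$.
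\end{proof}

\subsection{Multiplication from powers of $p$} \label{subsec:Pheidas}

For $n, m \in \bN$, we write $n \pdiv m$ if $n \geq 1$ and $m = p^s n$ for some $s \in \bN$.

\begin{prop}[Pheidas \cite{Phe87}] \label{prop:Pheidas}
The graph of multiplication on $\bN$ can be defined from $0$, $1$, $+$, $=$, and $\pdiv$
by means of ``and'', ``or'', and existential quantifiers.
\end{prop}
\begin{proof}
The relations $\leq$ and $<$ are definable, and so is the set of powers of $p$.
In this proof $y, z, Y, Z$ denote powers of $p$.

First suppose $y > 1$. Then $Y = yz$ if and only if $Y > z$ and $(y + 1) \pdiv (Y + z)$.
Indeed, if $Y > z$ and $Y + z = p^j (y + 1)$, then comparing $p$-adic valuations gives $z = p^j$.

Next we note that, for integers $\alpha \geq \beta \geq 1$,
an equality $\alpha p^i + \beta p^j = (\alpha + \beta) p^h$ implies $i \leq j$,
since otherwise $p^i / 2 < p^h < p^i$.
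It follows that, for $n \geq 1$, we have $m = zn$ if and only if
\[
n \pdiv m, \qquad (n + 1) \pdiv (m + z), \qquad (y + n) \pdiv (yz + m) \ \text{ for some $y > n$}.
\]
Indeed, if $m = p^i n$ and $z = p^s$, then the second condition gives $i \leq s$ and the third gives $s \leq i$.
Hence multiplication of an arbitrary element of $\bN$ by a power of $p$ is definable.

Finally, $n_3 = n_1 n_2$ if and only if there are $y, z, Z$ and $U, V, i, j \in \bN$ such that
\begin{gather*}
y > n_1, n_2, n_3, \qquad z > y^2, \\
(z - 1) U = Z - 1, \qquad (z - 1) V = (Z - 1) n_2, \\
U = n_1 + (z - 1) i, \qquad V = n_3 + (z - 1) j.
\end{gather*}
These conditions give $V = U n_2$, hence $n_3 \equiv n_1 n_2 \pmod{z - 1}$, and both sides are less than $z - 1$.
For the converse, take $y$ and $z$ large and $Z = z^{n_1}$.
\end{proof}

\section{Frobenius orbits and valuations} \label{sec:Frobenius}

In this section and the next we work in Setting \ref{setting}, and all formulas are over $F$.

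\subsection{Frobenius orbits}

Let $\Fr(x, y)$ be the formula
\[
\bigvee_{i = 0}^{r - 1} \ \bigwedge_{c \in \bF_q} \ \exists z \ \bigl( x^{p^i} - c = z^{\ell} (y - c) \bigr).
\]

\begin{prop} \label{prop:Frobenius}
Let $x \in K \setminus k$.
\begin{enumerate}
\item \label{item:Frobenius:complete}
For every $s \in \bN$, the formula $\Fr(x, x^{p^s})$ holds in $F(x)$.
\item \label{item:Frobenius:sound}
If $y \in K$ and $\Fr(x, y)$ holds in $K$, then $y = x^{p^s}$ for some $s \in \bZ$.
\end{enumerate}
\end{prop}
\begin{proof}
(\ref{item:Frobenius:complete})
Write $s = i + rm$ with $0 \leq i < r$.
Since $x^{p^s} - c = (x^{p^i} - c)^{q^m}$, we can take $z = (x^{p^i} - c)^{(1 - q^m)/\ell}$.

(\ref{item:Frobenius:sound})
Replacing $x$ with a suitable $x^{p^i}$, we may assume that
$(x - c)/(y - c)$ is an $\ell$-th power in $K^*$ for every $c \in \bF_q$.
Since $\bigcap_n L^{p^n} = k$, we can write $x = x_1^{p^i}$ with $i \in \bZ$ and $x_1 \in L \setminus L^p$.
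If $y \notin k$ we write $y = y_1^{p^j}$ in the same way, and if $y \in k$ we put $y_1 = y$ and $j = 0$.
By symmetry we may assume $d := \deg x_1 \geq \deg y_1$.

Let $S$ be the set of $P \in C(\bar{k})$ such that
$x_1(P) \in \bF_q$, the map $x_1 \colon C \to \bP^1$ is unramified at $P$, and $y_1$ is regular at $P$.
Since $x_1$ is separable, the Riemann--Hurwitz formula shows that
the sum of the ramification indices of its ramified points is at most $2(2g - 2 + 2d)$.
Moreover $y_1$ has at most $d$ poles. Hence
\[
\card{S} \geq qd - 2(2g - 2 + 2d) - d \geq (q - 5 - 4g) d > (\sqrt{q} + 1) d.
\]

Let $P \in S$ and $c = x_1(P)^{p^i} \in \bF_q$.
Then $\ord_P(x - c) = p^i \notin \ell \bZ[1/p]$, and so $\ord_P(y - c) \neq 0$.
As $y_1$ is regular at $P$, this means $y_1(P)^{p^j} = c$.
Choose $b \equiv i - j \pmod{r}$ with $\lvert b \rvert \leq r/2$.
We have shown that $y_1(P) = x_1(P)^{p^b}$ for all $P \in S$.

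Let $h = y_1 - x_1^{p^b}$ if $b \geq 0$, and $h = y_1^{p^{-b}} - x_1$ if $b < 0$.
Then $h \in L$ vanishes on $S$ and has at most $(\sqrt{q} + 1) d$ poles, counted with multiplicity.
Hence $h = 0$, and the assertion follows.
\end{proof}

\subsection{Comparison of valuations}

\begin{prop} \label{prop:Int}
There is a formula $\Int(x)$ with the following properties.
\begin{enumerate}
\item If $x \in F^*$ and $v(x) \geq 0$, then $\Int(x)$ holds in $F$.
\item If $x \in K$ and $\Int(x)$ holds in $K$, then $x \neq 0$ and $v(x) > -1/2$.
\end{enumerate}
\end{prop}

For a field $M \supset F$ and $\gamma \in M$, put $R = M[X]/(X^{\ell} - \gamma)$.
The condition that $\tau$ is a norm from $R[Y]/(Y^{\ell} - a)$ to $R$
is a system of $\ell$ polynomial equations in $\gamma$ and $\ell^2$ unknowns.
Let $\Nm(\gamma)$ be the corresponding formula.

\begin{lem} \label{lem:norm}
The formula $\Nm(\gamma)$ has the following properties.
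\begin{enumerate}
\item \label{item:norm:complete}
If $\gamma \in F^*$ has order prime to $\ell$ at both $\tau = 0$ and $\tau = \infty$, then $\Nm(\gamma)$ holds in $F$.
\item \label{item:norm:sound}
If $\gamma \in K$ and $v(\gamma - 1) > 0$, then $\Nm(\gamma)$ does not hold in $K$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{item:norm:complete})
Here $R$ is a global field, totally ramified over $\tau = 0$ and $\tau = \infty$.
So its constant field is $\bF_q$, and the order of $\tau$ at each place of $R$ is divisible by $\ell$.
The extension $R[Y]/(Y^{\ell} - a)$ is the constant field extension of degree $\ell$,
which is cyclic and everywhere unramified.
Hence $\tau$ is everywhere a local norm, and it is a norm by the Hasse norm theorem.

(\ref{item:norm:sound})
Embed $K$ in $K_v := \bigcup_n k(\!(\tau^{1/p^n})\!)$.
By Hensel's lemma $\gamma$ is an $\ell$-th power in $K_v$, so there is a $K$-algebra homomorphism $R \to K_v$.
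If $\Nm(\gamma)$ held, then $\tau$ would be a norm from $K_v[Y]/(Y^{\ell} - a)$.
This is an unramified field extension of $K_v$ of degree $\ell$,
so its nonzero norms have valuation in $\ell \bZ[1/p]$. But $v(\tau) = 1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Int}]
Let $\Neg(x)$ be the formula
\[
\Nm(1 + \tau x^{\ell}) \ \vee \ \Nm(1 + \tau (x + 1)^{\ell}).
\]
If it holds in $K$, then $v(x) < 0$ by Lemma \ref{lem:norm}(\ref{item:norm:sound}).

Conversely, let $x \in F$ with $v(x) < 0$.
At least one element $\xi \in \{x, x + 1\}$ does not vanish at $\tau = \infty$.
The orders of $\tau \xi^{\ell}$ at $\tau = 0$ and $\tau = \infty$ are then negative and prime to $\ell$,
and $1 + \tau \xi^{\ell}$ has the same orders.
So $\Neg(x)$ holds in $F$ by Lemma \ref{lem:norm}(\ref{item:norm:complete}).

We take $\Int(x)$ to be $\Neg(1/(\tau x^2))$.
\end{proof}

We write $\Eq(x, y)$ for $\Int(x/y) \wedge \Int(y/x)$.
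It holds in $F$ whenever $x, y \in F^*$ and $v(x) = v(y)$.
If it holds in $K$, then $\lvert v(x) - v(y) \rvert < 1/2$.

\section{Purely inseparable points on cubic curves} \label{sec:cubics}

The goal of this section is the following proposition.

\begin{prop} \label{prop:domain}
There is a formula $\Dom(z)$ with the following properties.
\begin{enumerate}
\item \label{item:domain:complete}
For every $n \in \bN$, there is $z \in F^*$ with $v(z) = n$ such that $\Dom(z)$ holds in $F$.
\item \label{item:domain:sound}
If $z \in K$ and $\Dom(z)$ holds in $K$, then $z \in L^*$ and $v(z) \in \bN$.
\end{enumerate}
\end{prop}

We use the notation of Section \ref{subsec:pencil}, and regard $\cE$ as a surface over $k$.
Fix $e \in \bN$ with $p^e \geq 2g + \card{\Sigma}$.

\subsection{A uniform bound on inseparability}

\begin{lem} \label{lem:bounded level}
Let $u \in L \setminus k$. If $x, y \in K$ satisfy $xy = u \, G(x, y, 1)$, then $x^{p^e}, y^{p^e} \in L$.
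\end{lem}
\begin{proof}
Let $n \in \bN$ be minimal such that $x, y \in L_n := L^{1/p^n}$. We may assume $n \geq 1$.
Let $C_n$ be the smooth projective curve over $k$ with function field $L_n$.
It has genus $g$, and $C_n \to C$ is purely inseparable of degree $p^n$.
The point $((x : y : 1), u)$ defines a morphism $f \colon C_n \to \cE$.
If $d$ is the degree of $u \colon C \to \bP^1$, then $\pi \circ f$ has degree $p^n d$,
whereas the reduced divisor $T = f^{-1}(D)_{\mathrm{red}}$ has degree at most $\card{\Sigma} \, d$.

Consider the pullback of logarithmic forms
\[
f^* \Omega^1_{\cE}(\log D) \to \Omega^1_{C_n}(T).
\]
Since $k$ is perfect, the elements of $L_n$ with zero differential are those of $L_n^p = L_{n-1}$.
By the minimality of $n$, one of $x$ and $y$ has nonzero differential, so the map is nonzero.
As $u \in L_{n-1}$, it vanishes on $f^* \pi^* \Omega^1_{\bP^1}(\log \Sigma)$.
By \eqref{eq:log sequence} it induces a nonzero map of line bundles $f^* \pi^* \cO(1) \to \Omega^1_{C_n}(T)$.
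Comparing degrees, we obtain
\[
p^n d \leq 2g - 2 + \card{\Sigma} \, d.
\]
Hence $p^n \leq 2g + \card{\Sigma}$, and $n \leq e$.
\end{proof}

\subsection{Points of prescribed valuation}

\begin{lem} \label{lem:points}
Let $m \geq 1$ and $u = \tau^{m+1} / G(\tau, \tau^m, 1)$.
For each $1 \leq n \leq m$, there are $x, y \in F$ with $xy = u \, G(x, y, 1)$ and $v(x) = n$.
\end{lem}
\begin{proof}
Since $G(0, 0, 1) \neq 0$, we have $v(u) = m + 1$.
In particular $u$ is nonconstant, and the cubic $E \colon XYZ = uG$ over $F$ is smooth.
We take as its origin a base point of the pencil on the line $Y = 0$.

The same equation defines a model of $E$ over $\bF_q[\tau]_{(\tau)}$ with special fiber $XYZ = 0$.
This model is regular except at the three vertices, where it has singularities of type $A_m$.
For example, near $(0 : 0 : 1)$ its equation is $xy = \tau^{m+1} \cdot (\text{unit})$.
Resolving them, we obtain the minimal regular model,
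whose special fiber is a cycle of $3(m + 1)$ rational curves.

Number these curves cyclically as $\Theta_0, \Theta_1, \dots$,
so that $\Theta_0$ is the line $Y = 0$, the curves $\Theta_1, \dots, \Theta_m$ lie over $(0 : 0 : 1)$,
and $\Theta_{m+1}$ is the line $X = 0$.
For $1 \leq n \leq m$, the function $x / \tau^n$ is a unit at the points of $\Theta_n$ lying on no other component.
Thus a point $(x, y) \in E(F)$ reduces to $\Theta_n$ if and only if $v(x) = n$ and $v(y) = m + 1 - n$.

The map $E(F) \to \bZ / 3(m + 1)\bZ$ that sends a point to the index of its component
is a homomorphism, since it is the map to the component group of the N\'eron model
(see \cite[Sections IV.9 and V.4]{Sil94}).
The point $P = (\tau, \tau^m)$ lies on $E$ and reduces to $\Theta_1$.
Hence $nP$ reduces to $\Theta_n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:domain}}

Let $\Cub(x)$ be the formula stating that $x \neq 0$ and that there are $w$ and $y$ with
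\[
\Fr(\tau, w), \qquad \Int(w / \tau), \qquad xy \, G(\tau, w, 1) = \tau w \, G(x, y, 1).
\]

Suppose it holds in $K$.
By Proposition \ref{prop:Frobenius} we have $w = \tau^{p^s}$ with $s \in \bZ$.
By Proposition \ref{prop:Int} we have $p^s > 1/2$, so that $s \geq 0$.
Then $u = \tau w / G(\tau, w, 1)$ belongs to $L \setminus k$, and $x^{p^e} \in L^*$ by Lemma \ref{lem:bounded level}.

Conversely, let $n \geq 1$. Take $m = p^s \geq n$ and $w = \tau^m$.
By Lemma \ref{lem:points} and the same two propositions,
there is $x \in F$ with $v(x) = n$ such that $\Cub(x)$ holds in $F$.

Hence the formula
\[
\Dom(z) \colon \qquad
\Int(z) \ \wedge \ \exists x \ \Bigl( \bigl( x = 1 \vee \Cub(x) \bigr) \wedge \bigvee_{i = 0}^{p^e - 1} z = \tau^i x^{p^e} \Bigr)
\]
has both of the required properties. \qed

\section{Undecidability} \label{sec:undecidability}

\begin{thm} \label{thm:main}
Let $k$ be a field of characteristic $p$ satisfying \eqref{eq:star},
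let $L$ be a finitely generated field extension of $k$, and let $t \in L$ be transcendental over $k$.
For every recursively enumerable set $A \subset \bN$,
there is a polynomial $H \in \bF_p[t][W, X_1, \dots, X_N]$ with the following properties.
\begin{enumerate}
\item If $w = t^{p^s}$ with $s \in A$, then $H(w, X_1, \dots, X_N)$ has a zero in $\bF_p(t)^N$.
\item For every other $w \in L^{\perf}$, it has no zero in $(L^{\perf})^N$.
\end{enumerate}
In particular, Hilbert's tenth problem with coefficients in $\bF_p[t]$ is undecidable
over every field $M$ with $\bF_p(t) \subset M \subset L^{\perf}$.
\end{thm}

Taking $k = \bF_p$, we obtain the following.

\begin{cor} \label{cor:finitely generated}
Let $L$ be a finitely generated field of characteristic $p$, and let $t \in L$ be transcendental over $\bF_p$.
No algorithm decides whether a given polynomial with coefficients in $\bF_p[t]$ has a zero in $L^{\perf}$.
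\end{cor}

\subsection{Interpretation of arithmetic}

In this subsection we are again in Setting \ref{setting}.
Let $\Dom_F \subset F$ and $\Dom_K \subset K$ be the sets defined by $\Dom$ in $F$ and in $K$ respectively.
We apply $v$ to tuples componentwise.

\begin{defn}
A formula $\Phi$ over $F$ \emph{represents} a set $B \subset \bN^d$ if the following two conditions are satisfied.
\begin{itemize}
\item If $z \in (\Dom_F)^d$ and $v(z) \in B$, then $\Phi(z)$ holds in $F$.
\item If $z \in (\Dom_K)^d$ and $\Phi(z)$ holds in $K$, then $v(z) \in B$.
\end{itemize}
\end{defn}

\begin{prop} \label{prop:represented}
Every recursively enumerable subset of $\bN^d$ is represented by a formula.
\end{prop}
\begin{proof}
The class of represented sets is closed under finite unions, finite intersections,
and adding, permuting, or identifying variables.
It is also closed under projections.
Indeed, if $\Phi(z, z')$ represents $B \subset \bN^{d+1}$,
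then $\exists z' \, (\Dom(z') \wedge \Phi(z, z'))$ represents the image of $B$ in $\bN^d$, by Proposition \ref{prop:domain}.

Since $v$ takes integer values on $\Dom_K$, the formulas
\[
\Eq(z, 1), \qquad \Eq(z, \tau), \qquad \Eq(z_1, z_2), \qquad \Eq(z_1 z_2, z_3)
\]
represent $\{0\}$, $\{1\}$, the diagonal, and the graph of addition.

We claim that the relation $\pdiv$ is represented by
\[
\Int(z_1 / \tau) \ \wedge \ \exists y \ \bigl( \Fr(z_1, y) \wedge \Int(y / z_1) \wedge \Eq(y, z_2) \bigr).
\]
If $z_1, z_2 \in \Dom_F$ satisfy $v(z_1) \geq 1$ and $v(z_2) = p^s v(z_1)$ with $s \in \bN$,
then this holds in $F$ with $y = z_1^{p^s}$.
Conversely, suppose it holds in $K$ for $z_1, z_2 \in \Dom_K$.
Then $n := v(z_1) \geq 1$. Hence $z_1 \notin k$, and $y = z_1^{p^s}$ for some $s \in \bZ$.
The condition $\Int(y / z_1)$ gives $p^s n > n - 1/2 \geq n/2$, which forces $s \geq 0$.
So $v(y) = p^s n$ is an integer, and it is equal to $v(z_2)$.

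By Proposition \ref{prop:Pheidas}, the graph of multiplication is represented.
Hence so is every projection of the set of solutions in $\bN$ of a polynomial equation over $\bZ$.
By the theorem of Davis, Putnam, Robinson, and Matiyasevich (see \cite{Dav73}),
every recursively enumerable set is of this form.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first reduce to Setting \ref{setting}.
The assertion depends only on $t$ and $L^{\perf}$, and it suffices to prove it after enlarging $L^{\perf}$.

Extend $t$ to a transcendence basis $t, t_2, \dots, t_d$ of $L$ over $k$.
Replace $k$ with $k(t_2, \dots, t_d)^{\perf}$, and $L$ with its compositum with this field.
This changes neither $L^{\perf}$ nor the finite subfields of $k$.
Now $k$ is perfect and $L$ is finite over $k(t)$.
Replacing $L$ with the separable closure of $k(t)$ in $L$, and then $k$ with its algebraic closure in $L$,
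we may assume that $L = k(C)$ for a smooth projective geometrically connected curve $C$
and that $t \colon C \to \bP^1$ is separable.
Condition \eqref{eq:star} still holds, since it is preserved by finite extensions.

Choose $c \in \overline{\bF}_p$ that is not a branch point of $t$, and a point $o \in C(\bar{k})$ above $c$.
Then $\tau = t - c$ is a uniformizer at $o$.
By Lemma \ref{lem:setting}, applied after adjoining $c$ to $k$, we may assume that we are in Setting \ref{setting}.
Enlarging $\bF_q$ inside $k$, we may also assume $c \in \bF_q$, so that $F = \bF_q(t)$.
Let $\varphi$ be the minimal polynomial of $c$ over $\bF_p$.
Then $v(\varphi(t)) = 1$, and so $v(\varphi(t^{p^s})) = p^s$ for all $s \in \bZ$.

By Proposition \ref{prop:represented}, the set $B = \{p^s \mid s \in A\}$ is represented by a formula $\Phi$.
Let $\Psi(w)$ be the formula
\[
\Fr(t, w) \ \wedge \ \exists z \ \bigl( \Dom(z) \wedge \Phi(z) \wedge \Eq(\varphi(w), z) \bigr).
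\]
If $s \in A$, then $\Psi(t^{p^s})$ holds in $F$.
Conversely, suppose $\Psi(w)$ holds in $K$.
Then $w = t^{p^s}$ with $s \in \bZ$, and $p^s$ differs by less than $1/2$ from an element of $B$.
Hence $s \geq 0$ and $p^s \in B$, that is, $s \in A$.

It remains to turn $\Psi$ into one polynomial over $\bF_p[t]$.
Write it as a system of equations with coefficients in $\bF_q[t]$, in $W$ and unknowns $Y_j$.
Choose a basis $\epsilon_1, \dots, \epsilon_r$ of $\bF_q$ over $\bF_p$,
substitute $Y_j = \sum_i \epsilon_i X_{ij}$, and set the coefficient of each $\epsilon_i$ equal to zero.
We obtain a system over $\bF_p[t]$.
For $W = t^{p^s}$ with $s \in A$, it has a solution in $\bF_p(t)$, because $F = \bigoplus_i \epsilon_i \bF_p(t)$.
Any solution in $K$ gives a solution of the original system in $K$.

By \eqref{eq:star}, the field $K$ does not contain $\overline{\bF}_p$.
So there is a binary form over $\bF_p$ of positive degree whose only zero in $K^2$ is $(0, 0)$.
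Applying it repeatedly, we merge the equations into a single equation $H = 0$.

For the last assertion, take $A$ recursively enumerable but not recursive.
Then $H(t^{p^s}, X_1, \dots, X_N)$ has a zero in $M^N$ if and only if $s \in A$. \qed

\begin{rem}
Condition \eqref{eq:star} is needed for the element $a$, and hence for the comparison of valuations in Proposition \ref{prop:Int}.
Our proof therefore does not cover $\overline{\bF}_p(t^{1/p^\infty})$, and we make no claim about that field.
\end{rem}

\section{The case of global fields} \label{sec:global}

For global fields, the approximate formulas above can be made exact.
When $p > 2$, the assertion on the valuation ring in the next theorem is due to Eisentr\"ager \cite{Eis05}.

\begin{thm} \label{thm:value group}
Let $L$ be a global function field of characteristic $p$, and let $v$ be a place of $L$, normalized by $v(L^*) = \bZ$.
Extend $v$ to $K = L^{\perf}$.
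Then the sets $\{x \in K \mid v(x) \geq 0\}$ and $\{x \in K^* \mid v(x) \in \bZ\}$ are defined in $K$ by formulas over $L$.
\end{thm}
\begin{proof}
Constant field extensions are unramified.
By restriction of scalars, as in the proof of Theorem \ref{thm:main},
it suffices to prove the theorem after a finite extension of this kind.
So we may assume that we are in Setting \ref{setting} with $k = \bF_q$.

Choose a place $v' \neq v$ of $L$, an element $\theta \in L$ with $v(\theta) = 1$ and $v'(\theta) = -1$,
and a central simple $L$-algebra $\Lambda$ of degree $\ell$ ramified exactly at $v$ and $v'$.
Let $\Nm'(\gamma)$ be the formula stating that there is an $L$-algebra homomorphism
from $\Lambda$ to the ring of $\ell \times \ell$ matrices over $K[X]/(X^{\ell} - \gamma)$.

The field $K_v$ in the proof of Lemma \ref{lem:norm} is a union of extensions of $p$-power degree of the completion of $L$,
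so it does not split $\Lambda$. Hence $\Nm'(\gamma)$ fails if $v(\gamma - 1) > 0$.
Suppose instead that neither $v(\gamma)$ nor $v'(\gamma)$ lies in $\ell \bZ[1/p]$.
Then the local degrees of $L(\gamma^{1/\ell})$ over $v$ and $v'$ are divisible by $\ell$,
and $\Nm'(\gamma)$ holds by the Albert--Brauer--Hasse--Noether theorem.

As in the proof of Proposition \ref{prop:Int}, it follows that the formula
\[
\Neg'(x) \colon \qquad \Nm'(1 + \theta x^{\ell}) \ \vee \ \Nm'(1 + \theta (x + 1)^{\ell})
\]
implies $v(x) < 0$, and that it holds in $K$ for every $x \in K$ with $v(x) \leq -1$.
By Proposition \ref{prop:Frobenius}, we obtain
\[
v(x) < 0 \iff x^q \neq x \ \wedge \ \exists y \ \bigl( \Fr(x, y) \wedge \Neg'(y) \bigr).
\]
The residue field at $v$ is $\bF_q$.
So $v(x) \geq 0$ if and only if $x^q = x$ or $v(1/(x^q - x)) < 0$, and the valuation ring is diophantine.

Finally, by Proposition \ref{prop:domain}, an element $x \in K^*$ satisfies $v(x) \in \bZ$
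if and only if $x z_1 / z_2$ is a unit of the valuation ring for some $z_1, z_2 \in \Dom_K$.
\end{proof}

\end{document}
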